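\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\bbl}{\mathbb L}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\im}{\mathrm i}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ (#1)}

\title[Large solutions to the full N-S equation]{Compressible Navier-Stokes equation with large $L^1$ initial data:\\ optimal decay and diffusion waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
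Wang, Yu and Zhang proved the global stability of a constant state of the 1-D full compressible Navier-Stokes equation under perturbations that are small in $BV\cap L^1$. We remove both the smallness and the $BV$ assumption. For every integrable perturbation of finite energy and entropy, with specific volume bounded above and away from zero, the weak solution stays bounded in $L^1$. It decays at the heat kernel rate in every $L^p$, $1\le p\le\infty$, and the gradients of velocity and temperature decay faster by a factor $t^{-1/2}$. The solution converges in $L^1$ to three diffusion waves whose masses may be arbitrarily large. The main step is the optimal $L^2$ decay. We bound the primitives of the characteristic waves by a duality argument, remove their self-interaction by the Hopf-Cole transformation, and control the remaining interactions by transversality.
\end{abstract}

\maketitle
\tableofcontents

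\section{Introduction}\label{sec:1}

A viscous and heat-conducting polytropic gas on the line is described in the Lagrangian mass coordinate by
\begin{equation}\label{NS}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+\Big(\frac{K\theta}{v}\Big)_x=\Big(\frac{\mu u_x}{v}\Big)_x,\\
&\Big(c_v\theta+\frac{u^2}{2}\Big)_t+\Big(\frac{K\theta u}{v}\Big)_x=\Big(\frac{\kappa\theta_x+\mu uu_x}{v}\Big)_x .
\end{aligned}\right.
\end{equation}
The unknowns are the specific volume $v$, the velocity $u$ and the temperature $\theta$, and $K,c_v,\mu,\kappa$ are positive constants. The initial data $(v_0,u_0,\theta_0)$ will be an integrable perturbation of the state $(1,0,1)$. Measuring $x$, $t$, $u$ in the units $\mu/\sqrt K$, $\mu/K$, $\sqrt K$ only changes the values of $c_v$ and $\kappa$, so we assume from now on that
\[
K=\mu=1,\qquad\text{and we put}\qquad \alpha=1/c_v,\qquad \gamma=1+\alpha .
\]
We write $\|\cdot\|_p$ for the norm of $L^p(\R)$, $\|\cdot\|=\|\cdot\|_2$, and $\sigma_p=\frac12(1-\frac1p)$.

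For small smooth data, the decay rates and the convergence to diffusion waves go back to Kawashima \cite{Kaw}, Liu \cite{Liu} and Liu-Zeng \cite{LZ}. Small discontinuous data were studied by Hoff \cite{Hoff}. Building on the isentropic theory of Liu-Yu \cite{LY}, Wang, Yu and Zhang obtained the following result.

\begin{proposition}[\cite{WYZ1,WYZ2}]\label{prop:WYZ}
If $\|(v_0-1,u_0,\theta_0-1)\|_{BV\cap L^1}\le\delta$ and $\delta$ is sufficiently small, then \eqref{NS} has a global weak solution, and
\[
\sqrt{1+t}\,\|(v-1,u,\theta-1)(t)\|_\infty+\sqrt t\,\|(u_x,\theta_x)(t)\|_\infty\le C\delta,\qquad t>0 .
\]
\end{proposition}

Chen, Ha, Hu and Nguyen \cite{CHHN} lowered the regularity of $u_0$ and $\theta_0$, and Li, Wang and Yang \cite{LWY} treated reacting gases. Both works assume small data and $v_0\in BV$.

For large data, global existence is due to Kazhikhov-Shelukhin \cite{KS} and Kazhikhov \cite{Ka}, and well-posedness for data in Lebesgue spaces to Jiang-Zlotnik \cite{JZ}. Jiang \cite{Ji} and Li-Liang \cite{LL} proved time-independent bounds for $H^1$ solutions and their convergence to the constant state, without a rate. The closest result to ours is the recent theorem of Li and Liu \cite{LiLiu}. They consider large perturbations in $L^1\cap(H^3\times H^2\times H^2)$ of a weak viscous contact wave, and prove the $L^\infty$ rate $(1+t)^{-1/2}$ with a constant depending on the whole datum. Their proof shows that the primitives of the perturbation stay bounded, uses acoustic diffusion waves, and gives derivative estimates as well. Their main theorem gives neither an $L^1$ bound nor an $L^2$ rate. These do not follow from the $L^\infty$ rate and bounded primitives: a wave train of amplitude $t^{-1/2}$, wavelength $t^{1/2}$ and length $t$ has both properties, but its $L^2$ norm is of order one.

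We ask whether the $L^p$ theory of small solutions, down to $p=1$, holds for data of any size and without any derivative. The difficulty is that $L^1$ is the critical space for the quadratic nonlinearity. The masses are conserved, so a large solution never becomes small in $L^1$, and the system lacks the $L^1$ contraction principle of scalar equations. Our only assumption is that $v_0,\theta_0>0$ and, for some $N<\infty$,
\begin{equation}\label{data}
\|v_0\|_\infty+\|1/v_0\|_\infty+\|u_0\|_2+\|(v_0-1,\,u_0,\,\theta_0-1,\,\log\theta_0)\|_1\le N .
\end{equation}

To describe the limit profile, we introduce the characteristic speeds and the right and left eigenvectors of the equilibrium (see Appendix \ref{sec:A}):
\begin{equation}\label{eig}
\begin{aligned}
&\lambda_1=-\sqrt\gamma,\quad\lambda_3=\sqrt\gamma,&&r_i=(-1,\lambda_i,\alpha),&&l_i=\tfrac1{2\gamma}(-1,\lambda_i,1),&&\nu_i=\tfrac12+\tfrac{\kappa\alpha^2}{2\gamma}\quad(i=1,3),\\
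&\lambda_2=0,&&r_2=(1,0,1),&&l_2=\tfrac1\gamma(\alpha,0,1),&&\nu_2=\tfrac{\kappa\alpha}{\gamma}.
\end{aligned}
\end{equation}
Let $b_i=\lambda_i(\gamma+1)/4$ and $m_i=l_i\cdot\int_\R(v_0-1,\,u_0,\,\theta_0-1+\alpha u_0^2/2)\,dx$. The $i$-th diffusion wave $\omega_i$ is the self-similar solution of $\partial_t\omega_i+\lambda_i\partial_x\omega_i+b_i\partial_x(\omega_i^2)=\nu_i\partial_x^2\omega_i$ with mass $m_i$. Explicitly, $\omega_i=\partial_x\Omega_i$, where
\begin{equation}\label{wave}
h_i(\Omega_i(x,t))=h_i(m_i)\int_{-\infty}^x\Gamma_i(y,t)\,dy,\qquad h_i(s)=\int_0^se^{-b_ir/\nu_i}dr,\qquad \Gamma_i(x,t)=\frac{e^{-(x-\lambda_it)^2/(4\nu_it)}}{\sqrt{4\pi\nu_it}} .
\end{equation}

\begin{theorem}[Main Theorem: Large Time Behavior]\label{T1}
Suppose \eqref{data} holds. Then \eqref{NS} has a unique global weak solution in the sense of Definition \ref{def}. There is a constant $C$, depending only on $N$, $c_v$ and $\kappa$, such that for all $t\ge1$ and $1\le p\le\infty$ we have $C^{-1}\le v,\theta\le C$ and
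\begin{equation}\label{rates}
\|(v-1,u,\theta-1)(t)\|_p\le Ct^{-\frac12+\frac1{2p}},\qquad \|(u_x,\theta_x)(t)\|_p\le Ct^{-1+\frac1{2p}} .
\end{equation}
Moreover, for $1\le p\le\infty$,
\begin{equation}\label{profile}
\lim_{t\to\infty}t^{\frac12-\frac1{2p}}\Big\|(v-1,u,\theta-1)(t)-\sum_{i=1}^3\omega_i(t)\,r_i\Big\|_p=0 .
\end{equation}
\end{theorem}

For $BV$ data the estimates extend down to $t=0$. This gives Proposition \ref{prop:WYZ} for data of any size, with the gradient rate improved from $t^{-1/2}$ to $t^{-1}$ and with decay of the total variation of $v$.

\begin{theorem}[Large $BV$ data]\label{T2}
Suppose $\|(v_0-1,u_0,\theta_0-1)\|_{BV\cap L^1}\le N_1$ and $v_0,\theta_0\ge1/N_1$. Then for all $t>0$,
\[
\|(v-1,u,\theta-1)\|_1+\sqrt{1+t}\,\Big(\|(v-1,u,\theta-1)\|_\infty+\operatorname{TV}(v)\Big)+\sqrt{t(1+t)}\,\|(u_x,\theta_x)\|_\infty\le C(N_1,c_v,\kappa).
\]
\end{theorem}

\begin{remark}
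The rates \eqref{rates} are optimal. If some $m_i\ne0$, then \eqref{profile} gives $\|\theta-1\|_p\ge ct^{-\sigma_p}$ for large $t$. If $(m_1,m_3)\neq0$, the same holds for $u$. Matching lower bounds for $\theta_x$ and $u_x$ follow from $\|f\|_\infty\le\ell^{-1}\|f\|_1+\ell^{1-1/p}\|f_x\|_p$, with $\ell$ a large multiple of $\sqrt t$.
\end{remark}

\begin{remark}
The new content of Theorem \ref{T1} is \eqref{rates} and \eqref{profile}. We know of no earlier uniform $L^1$ bound or optimal $L^2$ rate for large data, even smooth data. Existence and uniqueness are close to \cite{JZ}, and we prove them only because they follow quickly from our estimates. Unlike \cite{LiLiu}, we do not treat different end states.
\end{remark}

The proof starts from a total dissipation $D(t)$ that is integrable in time. We mollify the solution and decompose it into characteristic waves $w_i$ with primitives $W_i$. Cubic terms are bounded by $\|W\|_\infty D$, which is \emph{linear} in $\|W\|_\infty$. Hence testing with an adjoint drift-diffusion equation bounds $W$ by Gronwall's inequality. The Hopf-Cole transformation then removes the self-interaction of each wave. The remaining quadratic terms are transversal, and their effect on the $L^2$ norm is \emph{quadratic} in that norm. This yields the rate $t^{-1/4}$, after which the Green's function gives the other estimates.

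Several ingredients are borrowed. The bounds for $v$ follow \cite{KS,Ji}, and the use of the stress as an unknown follows \cite{Hoff}. Bounded primitives, normal forms and an exponential transformation were used for large perturbations in \cite{LiLiu}, where the primitives are bounded by a different argument. Weighted estimates across characteristics come from \cite{Go,SX}, the transformation from \cite{Hopf}, and the splitting of frequencies at the scale $\sqrt t$ from \cite{Sch}.

Section \ref{sec:2} contains the basic estimates for large data, and Section \ref{sec:3} the bounds on the Green's function. The optimal $L^2$ decay is proved in Section \ref{sec:4}. In Section \ref{sec:5} we derive the remaining estimates and prove the two theorems.

\section{Preliminary}\label{sec:2}

In this section we define weak solutions and prove time-independent estimates that involve no derivative of the data. Unless otherwise stated, $c$, $C$ and the constants in $\lesssim$ and $\approx$ depend only on $N$, $c_v$, $\kappa$. Integrals without limits are taken over $x\in\R$.

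\subsection{Weak solutions}
Put
\[
P=\frac{\theta-u_x}{v},\quad q=\frac{\kappa\theta_x}{v},\quad\vartheta=\theta-1+\frac{\alpha u^2}2,\quad V=(v-1,u,\vartheta),\quad J=\big(u,\,1-P,\,\alpha(q-Pu)\big).
\]
Then \eqref{NS} reads $V_t=J_x$.

\begin{definition}\label{def}
A triple $(v,u,\theta)$ with $v,\theta>0$ is a global weak solution if, for every $T>0$,
\begin{enumerate}
\item $v,1/v\in L^\infty(\R\times(0,T))$, $\ v-1,u\in L^\infty(0,T;L^2)$, and $u_x,\theta-1\in L^2(0,T;L^2)$;
\item $t^{3/4}\big(\|u_x\|_\infty+\|\theta-1\|_{H^1}\big)\in L^\infty(0,T)$;
\item $V(t)=V_0+\partial_x\int_0^tJ\,ds$ in the sense of distributions.
\end{enumerate}
\end{definition}

Conditions (1) and (2) give $\|J(t)\|\le C_Tt^{-3/4}$, so (3) makes sense. The solutions of \cite{WYZ1,WYZ2} belong to this class. We shall approximate by the following smooth solutions. The $H^1$ theory is in \cite{KS,Ka}, and higher regularity propagates by the usual energy estimates.

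\begin{proposition}[\cite{KS,Ka}]\label{prop:K}
If $(v_0-1,u_0,\theta_0-1)\in C_c^\infty(\R)$ and $v_0,\theta_0>0$, then \eqref{NS} has a global solution with $(v-1,u,\theta-1)\in C^\infty([0,\infty);H^k)$ for all $k$. On bounded time intervals, $v$ and $\theta$ are bounded away from zero.
\end{proposition}

\emph{Until the end of Section \ref{sec:51}, $(v,u,\theta)$ is such a smooth solution, with data satisfying \eqref{data}.} It solves
\begin{equation}\label{sys}
v_t=u_x=\theta-Pv,\qquad u_t=-P_x,\qquad c_v\theta_t=q_x-Pu_x,\qquad vP_t=P_{xx}+\theta_t-Pu_x=P_{xx}+\alpha q_x-\gamma Pu_x .
\end{equation}
The relative entropy $\E=\frac12u^2+(v-1-\log v)+c_v(\theta-1-\log\theta)$ satisfies
\begin{equation}\label{ent}
\E_t+\Big((P-1)u-\frac{\theta-1}\theta q\Big)_x+\frac{u_x^2}{v\theta}+\frac{\kappa\theta_x^2}{v\theta^2}=0 .
\end{equation}
Let $\Sigma(t)$ be the integral of the last two terms. Then $\int\E(t)\,dx+\int_0^t\Sigma\,ds\lesssim1$.

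\subsection{Bounds of the specific volume}

\begin{lemma}\label{L:v}
For all $x\in\R$ and $0\le s\le t$, we have $v\approx1$ and $\exp\big(-\int_s^tP(x,r)\,dr\big)\lesssim e^{-c(t-s)}$. Moreover $\theta\gtrsim1$ for $t\ge1$.
\end{lemma}

\begin{proof}
The first equation of \eqref{sys} gives
\begin{equation}\label{vrep}
v(x,t)=v_0(x)e^{-\int_0^tP(x,r)dr}+\int_0^t\theta(x,s)e^{-\int_s^tP(x,r)dr}ds .
\end{equation}
Let $I$ be an interval of length one. The entropy bound and Jensen's inequality give $\int_Iv\approx\int_I\theta\approx1$ and $\int_I|\log\theta|\lesssim1$. Since $P_x=-u_t$, the oscillation of $\int_0^tP\,dr$ on $I$ is at most $\int_I|u(t)-u_0|\lesssim1$. So, with $b(t)=\exp\int_0^t\int_IP\,dx\,dr$, we have $\exp\int_0^tP(x,r)\,dr\approx b(t)$ on $I$, and
\begin{equation}\label{vrep2}
v(x,t)b(t)\approx1+\int_0^t\theta(x,s)b(s)\,ds,\qquad x\in I .
\end{equation}
Integration over $I$ shows that $H=1+\int_0^tb\,ds$ satisfies $H'=b\approx H$. Therefore
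\[
e^{-C(t-s)}\lesssim b(s)/b(t)\lesssim e^{-c(t-s)},
\]
which proves the exponential bound.

Next, $\operatorname{osc}_I\sqrt\theta\lesssim(\Sigma\int_Iv\theta)^{1/2}$, so $\sup_I\theta\lesssim1+\Sigma\sup_Iv$. Then \eqref{vrep2} and Gronwall's inequality give $v\lesssim1$. Also $\operatorname{osc}_I\log\theta\lesssim\Sigma^{1/2}$, so $\theta\ge\exp(-C-C\Sigma^{1/2})$. In every unit time interval, $\Sigma\lesssim1$ on a set of measure at least $1/2$, and at these times $\inf_x\theta\gtrsim1$. Hence \eqref{vrep2} gives $v\gtrsim1$, by its first term if $t\le1$ and by its second term if $t\ge1$. Finally,
\[
c_v\theta_t-q_x=\frac{u_x^2-\theta u_x}{v}\ge-C\theta^2 .
\]
The maximum principle, started from one of the above times in $[t-1,t]$, gives $\theta(t)\gtrsim1$.
\end{proof}

\subsection{Smoothing estimates}
Let $\tau=\tau(t)=\min\{t,1\}$ and $I_t=[t-\tau/2,t]$. We use the uniform Gronwall lemma in the following form. Suppose $Y'+Z\le aY+b$ with nonnegative functions, and $r\geq 0$. Then
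\begin{equation}\label{UG}
\int_{I_t}a\lesssim1,\quad \frac1\tau\int_{I_t}Y+\int_{I_t}b\lesssim\tau^{-r}\ \text{ for all }t\le t_*\qquad\Longrightarrow\qquad Y(t)+\int_{I_t}Z\lesssim\tau^{-r}\ \text{ for all }t\le t_* .
\end{equation}
To see this, start Gronwall's inequality at a time in $I_t$ where $Y$ is at most its mean, and then integrate the inequality over $I_t$. Put
\[
M=1+\|P\|_\infty+\|\theta\|_\infty+\|u_x\|_\infty\lesssim1+\|P-1\|_\infty+\|\theta-1\|_\infty .
\]

\begin{lemma}\label{L:smooth}
For all $t>0$, we have $\int_0^1\|u_x\|^2ds\lesssim1$, $M\lesssim\tau^{-3/4}$, and
\begin{gather*}
\|\theta-1\|^2\lesssim\tau^{-1/2},\qquad\|P-1\|^2+\|u_x\|^2\lesssim\tau^{-1},\qquad\|q\|^2\lesssim\tau^{-3/2},\qquad\|P_x\|^2\lesssim\tau^{-2},\\
\|\theta_t\|^2+\|q_x\|^2+\int_{I_t}\big(\|P_t\|^2+\|q_t\|^2\big)\lesssim\tau^{-5/2}.
\end{gather*}
\end{lemma}

\begin{proof}
\step{Step 1: temperature} Test the equation of $\vartheta$ with $\vartheta$ and that of $u$ with $u^3$. This gives
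\[
(\|\vartheta\|^2)'+c\|\theta_x\|^2\lesssim\|uu_x\|^2+\|\theta u\|^2,\qquad(\|u\|_4^4)'+c\|uu_x\|^2\lesssim\|\theta u\|^2 .
\]
Here $\|\theta u\|^2\lesssim\|\theta\|_\infty^2\lesssim1+\|\theta-1\|\|\theta_x\|$. So for a large constant $\Lambda$, the function $Y_1=\|\vartheta\|^2+\Lambda\|u\|_4^4$ satisfies
\[
Y_1'+c\big(\|\theta_x\|^2+\|uu_x\|^2\big)\lesssim1+Y_1 .
\]
The entropy bound gives $Y_1\lesssim1+\|\theta\|_\infty+\|u\|_\infty^2$, together with
\[
\|(\theta-2)_+\|_\infty^{3/2}\lesssim\|(\theta-2)_+\|_1^{1/2}\|\theta_x\|\lesssim\|\theta_x\|,\qquad\|u\|_\infty^3\lesssim\|u\|\|uu_x\|\lesssim\|uu_x\| .
\]
Hence $Y_1^3\lesssim1+\|\theta_x\|^2+\|uu_x\|^2$, and $Y_1'+cY_1^3\lesssim1$. It follows that $Y_1+\int_{I_t}\|\theta_x\|^2\lesssim\tau^{-1/2}$. From $(\|u\|^2)'+c\|u_x\|^2\lesssim1+\|\theta-1\|^2$ we then get $\int_t^{t+1}\|u_x\|^2\lesssim1$ for all $t\ge0$.

\step{Step 2: stress} Let $Y_2=\int v(P-1)^2$. Test the equation of $P$ with $P-1$, and use $\int|u_x|(P-1)^2\lesssim\|u_x\|Y_2^{3/4}\|P_x\|^{1/2}$. We obtain
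\begin{equation}\label{Y2}
Y_2'+\|P_x\|^2\lesssim(1+\|u_x\|^2)Y_2+\|\theta_x\|^2+\|u_x\|^2 .
\end{equation}
Since $\int_{I_t}Y_2\lesssim1$, \eqref{UG} gives $Y_2+\int_{I_t}\|P_x\|^2\lesssim\tau^{-1}$. Consequently $\|u_x\|^2\lesssim\tau^{-1}$. By $\|f\|_\infty^2\lesssim\|f\|\|f_x\|$, also $\int_{I_t}M^2\lesssim\tau^{-1/2}$, and hence $\int_{I_t}M\lesssim1$.

\step{Step 3: higher order} Let $Y_3=\int vq^2$, $Y_4=\|P_x\|^2$ and $Y_5=\|\theta_t\|^2$. Note that
\begin{equation}\label{ids}
\kappa\theta_{xt}=vq_t+u_xq,\qquad u_{xt}=\theta_t-vP_t-Pu_x,\qquad\|(Pu_x)_t\|\lesssim M\big(\|\theta_t\|+\|P_t\|+M\|u_x\|\big).
\end{equation}
Test the equation of $\theta$ with $\theta_t$, the equation of $P$ with $P_t$, and the time derivative of the equation of $\theta$ with $\theta_t$. This gives
\begin{align}
Y_3'+c\|\theta_t\|^2&\lesssim MY_3+M^2\|u_x\|^2,\label{Y3}\\
Y_4'+c\|P_t\|^2&\lesssim\|\theta_t\|^2+M^2\|u_x\|^2,\label{Y4}\\
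Y_5'+c\|q_t\|^2&\lesssim(M+\tau^{-1})Y_5+M^2\|q\|^2+\tau M^2\big(\|P_t\|^2+M^2\|u_x\|^2\big).\label{Y5}
\end{align}
We apply \eqref{UG} to \eqref{Y3} with $r=3/2$ and to \eqref{Y4} with $r=2$. Then $M\lesssim\tau^{-3/4}$, and \eqref{UG} applies to \eqref{Y5} with $r=5/2$. Finally $\|q_x\|\lesssim\|\theta_t\|+M\|u_x\|$.
\end{proof}

From now on we use the notations
\[
\U=(v-1,\,u,\,P-1,\,q,\,u_x),\qquad D=\|u_x\|^2+\|\theta_x\|^2+\|P_x\|^2,\qquad\bar D(t)=\int_{t-1/4}^tD\,ds,
\]
and $\Delta_hf=f(\cdot+h)-f$. For $t\ge1/4$, Lemma \ref{L:smooth} shows that $\|\U\|+\|\U\|_\infty+\|\theta\|_\infty+D\lesssim1$.

\begin{lemma}\label{L:unit}
For $t\ge1/2$,
\begin{gather}
D(t)+\|\U_t\|^2+\|\theta_t\|^2+\|q_x\|^2+\int_{t-1/8}^t\|P_{xt}\|^2ds\lesssim\bar D(t),\label{unit}\\
\|\Delta_hV\|+\|\Delta_h\U\|\lesssim(1+|h|)D^{1/2}.\label{diff}
\end{gather}
\end{lemma}

\begin{proof}
Let $Y_6=\int v(q_t^2+P_t^2)$. Differentiate the equations of $\theta$ and $P$ in time, and test them with $\theta_{tt}$ and $P_t$. Using \eqref{ids} and $\kappa\theta_{xtt}=vq_{tt}+2u_xq_t+u_{xt}q$, we find for $t\ge1/4$ that
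\[
Y_6'+c\big(\|\theta_{tt}\|^2+\|P_{xt}\|^2\big)\lesssim Y_6+\|\theta_t\|^2+D,\qquad(\|u_x\|^2)'\lesssim\|\theta_t\|^2+\|P_t\|^2+D .
\]
Apply the argument of \eqref{UG} to \eqref{Y3}, \eqref{Y4}, \eqref{Y5} and these two inequalities, in this order, on intervals shrinking from $[t-\frac14,t]$ to $[t-\frac18,t]$. At each stage, the time integrals that are needed have already been bounded by $C\bar D(t)$. This proves \eqref{unit}.

In \eqref{diff} only $\Delta_hv$ needs an argument. From $Pv=\theta-u_x$ we get $\|P\Delta_hv\|\lesssim(1+|h|)D^{1/2}$. Moreover
\begin{equation}\label{cube}
\|(P-1)^3\|\lesssim\|P-1\|^2\|P_x\|\lesssim\|P_x\| .
\end{equation}
Now multiply $\Delta_hv$ by $1=P\big(1+(1-P)+(1-P)^2\big)+(1-P)^3$.
\end{proof}

\subsection{A Lyapunov functional}

\begin{lemma}\label{L:lyap}
There is a function $e(t)$, $t\ge1$, such that $e\approx\|\U\|\approx\|V\|+\|u_x\|+\|\theta_x\|$ and $(e^2)'+cD\le0$. In particular, $e$ is nonincreasing and $\int_t^\infty D\,ds\lesssim e(t)^2\lesssim1$.
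\end{lemma}

\begin{proof}
Define $\phi$ by $\phi(1)=\phi'(1)=0$ and $\phi''(P)=e^{(1/\gamma-2)(P-1)}$. Taylor expansion gives
\[
\gamma P\phi'(P)-\phi(P)=\gamma(P-1)+R(P),\qquad R(P)=O(|P-1|^3).
\]
Multiply the equation of $P$ by $\phi'(P)$ and use $\int(P-1)u_x=\int uu_t$. We obtain
\[
\frac d{dt}\int\Big(v\phi(P)+\frac\gamma2u^2\Big)+\int\phi''(P)P_x^2=-\alpha\int\phi''(P)P_xq-\int R(P)u_x .
\]
By \eqref{cube}, the right side is $O(\|P_x\|(\|\theta_x\|+\|u_x\|))$. For $t\ge1$ we also have $\Sigma\approx\|u_x\|^2+\|\theta_x\|^2$, and $Y_3'\lesssim\Sigma$ by \eqref{Y3}. Thus we may take
\[
e^2=\Lambda\int\E+\int\Big(v\phi(P)+\frac\gamma2u^2\Big)+Y_3
\]
with $\Lambda$ large. The equivalence of the norms follows from $\theta=Pv+u_x$.
\end{proof}

\section{Green's function}\label{sec:3}

We write \eqref{NS} as
\begin{equation}\label{lin}
V_t+AV_x-BV_{xx}=\N_x,\qquad A=\begin{pmatrix}0&-1&0\\-1&0&1\\0&\alpha&0\end{pmatrix},\qquad B=\operatorname{diag}(0,1,\kappa\alpha),
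\end{equation}
where $\N$ is a quadratic form in $\U$:
\begin{equation}\label{N}
\N=\Big(0,\ (v-1)(P-1)+\tfrac\alpha2u^2,\ -\alpha\big((v-1)q+(P-1)u+\kappa\alpha uu_x\big)\Big).
\end{equation}
The Green's function $\G$ has the symbol $e^{t\bbl(\xi)}$, where $\bbl(\xi)=-\im\xi A-\xi^2B$. Pointwise bounds for it are given in \cite{LZ,WYZ1}. We need only $L^p$ bounds, and we include a short proof that covers all values of $c_v$ and $\kappa$. Let $E_{jk}$ be the matrix units, $\Pi=\operatorname{diag}(0,1,1)$, and $\delta$ the Dirac mass. We fix the mollifier
\[
\rho(x)=\frac1{\pi\cosh x},\qquad\text{so that}\qquad\int\rho=1,\qquad|\rho^{(k)}|\le C_k\rho .
\]

\begin{lemma}\label{L:G}
Convolution with $\G(t)$ is bounded on $L^2$, uniformly in $t$. For $1\le p\le\infty$,
\begin{align*}
&\|\G-e^{-t}\delta E_{11}\|_p\lesssim t^{-\sigma_p},\qquad\|\G_t+e^{-t}\delta E_{11}\|_p+\|\rho'*\G\|_p\lesssim t^{-\frac12-\sigma_p},&&t\ge\tfrac12,\\
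&\|\G_x\Pi+e^{-t}\delta E_{12}\|_p\lesssim t^{-\frac12-\sigma_p},&&t>0 .
\end{align*}
\end{lemma}

\begin{proof}
The matrix $S=\operatorname{diag}(1,1,c_v)$ symmetrizes $A$, and $SB\ge0$. This gives the $L^2$ bound. For the other bounds we use a smooth partition of the frequencies and the inequalities $\|f\|_1^2\lesssim\|\hat f\|\,\|\partial_\xi\hat f\|$ and $\|f\|_\infty\lesssim\|\hat f\|_1$.

\step{Low frequencies} The eigenvalues of $A$ are simple. So for small $\xi$ we have $e^{t\bbl}=\sum_je^{t\mu_j(\xi)}\Pi_j(\xi)$, with analytic $\Pi_j$ and $\mu_j=-\im\lambda_j\xi-\nu_j\xi^2+O(\xi^3)$. After removing the translation factor $e^{-\im\lambda_j\xi t}$, each term is $O(e^{-c\xi^2t})$, with $\xi$-derivative $O((1+|\xi|t)e^{-c\xi^2t})$. This gives the bound $(1+t)^{-\sigma_p}$. An extra factor $\xi$ or $\mu_j(\xi)$ gains $(1+t)^{-1/2}$.

\step{Middle frequencies} Let $\xi\ne0$, and suppose $\bbl(\xi)$ has an eigenvalue with nonnegative real part. By the symmetrizer, the last two components of its eigenvector vanish. The second row of the eigenvalue equation then shows that the first component vanishes too, which is impossible. Thus $e^{t\bbl}$ and its $\xi$-derivative are $O(e^{-ct})$ on compact subsets of $\{\xi\ne0\}$.

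\step{High frequencies} The matrix $\xi^{-2}\bbl=-B-\im A/\xi$ is analytic in $1/\xi$, and $0$ is a simple eigenvalue of $B$. Hence $e^{t\bbl}=e^{t\mu_0(\xi)}\Pi_0(\xi)+\hat\G_\flat$, where $\mu_0$ and $\Pi_0$ are analytic in $1/\xi$. The perturbation formulas give
\[
\mu_0=-1+O(\xi^{-1}),\qquad\Pi_0=E_{11}+O(\xi^{-1}),\qquad\im\xi\,\Pi_0\Pi=-E_{12}+O(\xi^{-1}).
\]
A Cauchy integral around the two negative eigenvalues of $-B$ gives $|\hat\G_\flat|+|\xi\partial_\xi\hat\G_\flat|\lesssim e^{-c\xi^2t}$. So $\G_\flat$ satisfies the required bounds with an additional factor $e^{-ct}$. Consider next the terms coming from $e^{t\mu_0}\Pi_0$. After subtracting the stated Dirac masses, each is the sum of $O(e^{-ct})\,\im\xi/(1+\xi^2)$ and a symbol that, together with its derivative, is $O(e^{-ct}(1+\xi^2)^{-1})$. Since $\im\xi/(1+\xi^2)$ is the transform of $-\frac12\operatorname{sgn}(x)e^{-|x|}$, these terms are $O(e^{-ct})$ in $L^1\cap L^\infty$.
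\end{proof}

Since $\N=\Pi\N$, Lemma \ref{L:G} applies to Duhamel's formula
\begin{equation}\label{Duh}
V(t)=\G(t-t')*V(t')+\int_{t'}^t\G_x(t-s)*\N(s)\,ds .
\end{equation}
By \eqref{N} and Lemma \ref{L:smooth}, $\|\N\|_1\lesssim\|(v-1,u)\|\,\|\U\|\lesssim s^{-3/4}$ for $s\le1$. For $s\ge1$ we have $\|\N\|_1\lesssim e^2$. Taking $t'=0$, we conclude that
\begin{equation}\label{L1}
\|V(t)\|_1\lesssim1+\int_{\min\{1,t\}}^t\frac{e(s)^2}{\sqrt{t-s}}\,ds,\qquad t\ge\tfrac12 .
\end{equation}
Thus the uniform $L^1$ bound will follow from the optimal $L^2$ rate $e\lesssim t^{-1/4}$.

\section{Optimal decay in $L^2$}\label{sec:4}

Throughout this section $t\ge1$. We derive equations for the characteristic waves, bound their primitives, and then prove the decay of $e(t)$.

\subsection{Characteristic waves}
Let $z=\rho*V$, and define $d\ge0$ by
\[
d(x,t)^2=\int\rho(x-y)\Big(|V(y,t)-z(x,t)|^2+u_x(y,t)^2+\theta_x(y,t)^2\Big)dy .
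\]
The first part of this integral equals $\frac12\iint\rho(x-y)\rho(x-y-h)|\Delta_hV(y)|^2dy\,dh$, and the product of the two kernels is $O(e^{-|x-y|/2-|h|/2})$. By \eqref{diff} and Lemma \ref{L:lyap},
\begin{equation}\label{d}
\|d\|+\|d\|_\infty+\|V-z\|\lesssim\min\{D^{1/2},e\},\qquad|z_x|+|z_{xx}|\lesssim d .
\end{equation}
Let $L$ be the matrix with rows $l_i$.

\begin{lemma}\label{L:red}
There are a constant matrix $C_0$ and quadratic forms $Q_i$ with the following properties. The coefficient of $w_i^2$ in $Q_i(w)$ is $b_i$. The functions $w=Lz+C_0Lz_x$ and $W=\int_{-\infty}^xw\,dy$ satisfy
\begin{equation}\label{red}
\partial_tW_i+\lambda_iw_i+Q_i(w)=\nu_i\partial_xw_i+\partial_xf_i+g_i,\qquad i=1,2,3,
\end{equation}
where $f$ is a constant matrix times $z_x$, and
\begin{equation}\label{mn}
|w_x|+|f|+|f_x|\lesssim d,\qquad|g|\lesssim\mathfrak m:=|w|^3+|w|d+d^2 .
\end{equation}
Moreover $\|w\|+\|w\|_\infty\lesssim e\lesssim\|w\|+D^{1/2}$, and
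\begin{equation}\label{sq}
(w_j^2)_t+\lambda_j(w_j^2)_x=\partial_xX_j+H_j,\qquad|X_j|\lesssim\mathfrak m,\qquad|H_j|\lesssim|w|^2d+d^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $J=-F(V)+BV_x+R$, where $F(V)=(-u,\ \theta/v-1,\ \alpha\theta u/v)$ and $|R|\lesssim|V|(|u_x|+|\theta_x|)$. The map $F$ is smooth on a compact convex set containing the ranges of $V$ and $z$. Write $F(V)=AV+F_2(V)+O(|V|^3)$ with $F_2$ quadratic, and put $Q(w)=LF_2(L^{-1}w)$. The coefficients $b_i$ are computed in Appendix \ref{sec:A}. Mollifying the equation gives
\[
z_t+(F(z)-Bz_x)_x=\tilde R_x,\qquad\tilde R=F(z)-\rho*F(V)+\rho*R .
\]
Expand $F(V(y))$ to first order at $z(x)$. This shows $\rho*F(V)=F(z)+O(d^2)$ and $\rho'*F(V)=F'(z)z_x+O(d^2)$. Using also $|V(y)|\le|z(x)|+|V(y)-z(x)|$, we get $|\tilde R|+|\tilde R_x|\lesssim|z|d+d^2$.

Let $\zeta=Lz$, $\tilde B=LBL^{-1}$, $\boldsymbol\lambda=\operatorname{diag}(\lambda_i)$ and $\boldsymbol\nu=\operatorname{diag}(\nu_i)$, so that $\boldsymbol\nu$ is the diagonal part of $\tilde B$. Let $\tilde F(\zeta)=L(F(z)-Az)=Q(\zeta)+O(|\zeta|^3)$. Since $W=\int_{-\infty}^x\zeta+C_0\zeta$, we find
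\[
W_t+\boldsymbol\lambda w-\boldsymbol\nu w_x=(\tilde B-\boldsymbol\nu+\boldsymbol\lambda C_0-C_0\boldsymbol\lambda)\zeta_x+(C_0\tilde B-\boldsymbol\nu C_0)\zeta_{xx}+(1+C_0\partial_x)\big(L\tilde R-\tilde F(\zeta)\big).
\]
We choose $(C_0)_{ij}=\tilde B_{ij}/(\lambda_j-\lambda_i)$ for $i\ne j$ and $(C_0)_{ii}=0$. Then the first term on the right vanishes. The second term is $f_x$. The last term is $-Q(w)+O(\mathfrak m)$, because $|w-\zeta|\lesssim d\lesssim1$. This proves \eqref{red} and \eqref{mn}, and the norm comparison follows from \eqref{d}.

Finally, $\partial_tw_j+\lambda_j\partial_xw_j=\partial_x\Theta_j$ with $|\Theta_j|\lesssim|w|^2+d$. So \eqref{sq} holds with $X_j=2w_j\Theta_j$ and $H_j=-2\Theta_j\partial_xw_j$.
\end{proof}

\subsection{Bounded primitives}
Let $\A(t)=\|W(t)\|_\infty$. By \eqref{L1}, $\A$ is locally bounded and $\A(1)\le\|w(1)\|_1\lesssim1$. Integrating by parts in $\int w_i^3\partial_xW_i$, and then using $\|w\|_\infty^3\lesssim\|w\|_4^2\|w_x\|$, we obtain
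\begin{equation}\label{GN}
\|w\|_4^2\lesssim\A D^{1/2},\qquad\|w\|_\infty^3\lesssim\A D,\qquad\|H_j\|_1\lesssim(1+\A)D .
\end{equation}
By \eqref{sq}, any smooth weight $0\le\Psi\le1$ with $\psi=\Psi_x$ satisfies
\begin{equation}\label{weight}
\frac d{dt}\int w_j^2\Psi=\int w_j^2(\Psi_t+\lambda_j\psi)+O\Big(\int\mathfrak m|\psi|+(1+\A)D\Big).
\end{equation}

\begin{lemma}\label{L:W}
We have $\A(t)\lesssim1$ for all $t\ge1$.
\end{lemma}

\begin{proof}
Fix $i$, $x_1\in\R$ and $t_1>1$. Write $Q_i(w)=a\,w_i+Q^\perp$, where $a$ is linear in $w$ and $|Q^\perp|\lesssim\sum_{j\ne i}w_j^2$. Let $\psi$ solve the backward problem
\[
\psi_t+\big((\lambda_i+a)\psi\big)_x+\nu_i\psi_{xx}=0\quad\text{for }1\le t\le t_1,\qquad\psi(x,t_1)=\rho(x-x_1).
\]
The coefficients are smooth and bounded. So $\psi\ge0$, $\int\psi=1$, and $\psi$ decays exponentially in $x$. The primitive $\Psi=\int_{-\infty}^x\psi$ takes values in $[0,1]$ and satisfies $\Psi_t=-(\lambda_i+a)\psi-\nu_i\psi_x$.

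\step{Step 1: the adjoint solution} As in \eqref{GN}, $\|\psi\|_4^2\lesssim\|\psi_x\|$. Therefore
\[
-\frac12(\|\psi\|^2)'+\nu_i\|\psi_x\|^2=\frac12\int a_x\psi^2\lesssim D^{1/2}\|\psi_x\| .
\]
Since $D$ is integrable, $\int_1^{t_1}\|\psi_x\|^2dt\lesssim1$, independently of $\A$. Next,
\[
\int\mathfrak m\psi\le\|w\|_\infty^3+\|w\|_4\|d\|\|\psi\|_4+\|d\|_\infty^2\lesssim(1+\A)D+D^{1/2}\|\psi_x\| .
\]
With $\mathcal K=1+\int_1^{t_1}\A D\,dt$, it follows that $\int_1^{t_1}\!\int\mathfrak m\psi\lesssim\mathcal K$.

\step{Step 2: the transversal waves} Let $j\ne i$. In \eqref{weight} we have
\[
\int w_j^2(\Psi_t+\lambda_j\psi)=(\lambda_j-\lambda_i)\int w_j^2\psi-\int aw_j^2\psi+\nu_i\int(w_j^2)_x\psi ,
\]
and the last two terms are $O(\int\mathfrak m\psi)$. Since $\lambda_j\ne\lambda_i$ and $\int w_j^2\Psi\lesssim1$, integration in time gives $\int_1^{t_1}\!\int w_j^2\psi\lesssim\mathcal K$.

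\step{Step 3: duality} By \eqref{red} and the equation of $\psi$,
\[
\frac d{dt}\int W_i\psi=\int(g_i-Q^\perp)\psi-\int f_i\psi_x .
\]
Steps 1 and 2 give $|(\rho*W_i)(x_1,t_1)|\lesssim\A(1)+\mathcal K$. Also $|W_i-\rho*W_i|\lesssim\|w\|_\infty\lesssim1$. Thus $\A(t_1)\lesssim1+\int_1^{t_1}\A D\,dt$, and Gronwall's inequality finishes the proof.
\end{proof}

Write $w^\perp=(w_j)_{j\ne i}$, the index $i$ being understood.

\begin{lemma}\label{L:trace}
Let $k\ge0$ be smooth and bounded with $\int k=1$, and let $I\subset[1,\infty)$ be a bounded interval. Then
\[
\int_I\!\int k(x-\lambda_is)|w^\perp(x,s)|^2dx\,ds\lesssim\big(1+\|k\|_\infty|I|^{1/2}\big)\Big(\sup_I\|w\|^2+\int_ID\,ds\Big).
\]
\end{lemma}

\begin{proof}
Take $\Psi=\int_{-\infty}^{x-\lambda_is}k$ in \eqref{weight}. By \eqref{GN} and Lemma \ref{L:W}, $\int\mathfrak m\psi\lesssim D+\|k\|_\infty\|w\|D^{1/2}$. Now integrate over $I$.
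\end{proof}

\subsection{Hopf-Cole transformation and decay}
With $h_i$ as in \eqref{wave}, put $\Phi_i=h_i(W_i)$ and $\varphi_i=h_i'(W_i)$. By Lemma \ref{L:W}, $\varphi_i\approx1$. Write $Q_i(w)=b_iw_i^2+S_i$, so that $|S_i|\lesssim|w||w^\perp|$. Since $\nu_ih_i''=-b_ih_i'$, the term $b_iw_i^2$ cancels, and \eqref{red} becomes
\begin{equation}\label{HC}
(\partial_t+\lambda_i\partial_x-\nu_i\partial_x^2)\Phi_i=\mathcal F_i:=\varphi_i(-S_i+\partial_xf_i+g_i)=-\varphi_iS_i+\partial_x(\varphi_if_i)+O(\mathfrak m).
\end{equation}
Moreover $\partial_x\Phi_i=\varphi_iw_i$. By \eqref{d} and \eqref{GN},
\begin{equation}\label{HCb}
\|\partial_x\Phi_i(1)\|_1\lesssim1,\qquad\|\partial_x^2\Phi_i\|+\|\mathcal F_i\|\lesssim D^{1/2},\qquad\|\mathfrak m\|\lesssim eD^{1/2}.
\end{equation}
We write $\rho_T(x)=T^{-1/2}\rho(x/\sqrt T)$.

\begin{lemma}\label{L:key}
Let $0<\eta\le1/4$ and $T\ge1/\eta$. Then
\begin{equation}\label{key}
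\begin{aligned}
e(T)\le{}&C\Big(T^{-1/4}+\eta^{1/2}e(T/2)+T^{-1/2}\int_1^{\eta T}D^{1/2}ds\Big)\\
&+C_\eta\min\Big\{\Big(\int_{\eta T}^TD\,ds\Big)^{1/2},\ e(\eta T)\big(e(\eta T)+T^{-1/2}\big)\Big\},
\end{aligned}
\end{equation}
where $C$ is independent of $\eta$.
\end{lemma}

\begin{proof}
Choose $t\in[T/2,T]$ with $D(t)\lesssim e(T/2)^2/T$. Then
\[
e(T)\le e(t)\lesssim\sum_i\|\partial_x\Phi_i(t)\|+T^{-1/2}.
\]
Fix $i$ and drop it from the notation. Let $Y=\exp(\eta T\nu\partial_x^2)\,\Phi_x(t)$. By \eqref{HCb},
\[
\|\Phi_x(t)-Y\|\lesssim(\eta T)^{1/2}\|\Phi_{xx}(t)\|\lesssim\eta^{1/2}e(T/2).
\]
Let $\mathcal G(x,s)=\Gamma(x+\lambda\eta T,\,t-s+\eta T)$, a Gaussian centered at $\lambda(t-s)$. By \eqref{HC},
\[
Y=\mathcal G(1)*\Phi_x(1)+\int_1^t\mathcal G_x(s)*\mathcal F(s)\,ds .
\]
The first term is $O(T^{-1/4})$ in $L^2$. For $s\le\eta T$ we have $t-s\ge T/4$, so $\|\mathcal G_x(s)\|_1\lesssim T^{-1/2}$. This part of the integral gives the third term in \eqref{key}.

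For $\eta T\le s\le t$ we have
\[
|\mathcal G_x(x,s)|\le C_\eta T^{-1/2}\rho_T(x-\lambda(t-s)),\qquad\|\mathcal G_{xx}(s)\|_1\le C_\eta T^{-1}.
\]
Using $\|\mathcal F\|\lesssim D^{1/2}$ and the Cauchy-Schwarz inequality in time, we get the first entry of the minimum. For the second entry we use the last expression in \eqref{HC}. The terms $\partial_x(\varphi f)$ and $O(\mathfrak m)$ contribute at most
\[
C_\eta\big(T^{-1}+T^{-1/2}e(\eta T)\big)\int_{\eta T}^TD^{1/2}ds\le C_\eta\big(T^{-1/2}+e(\eta T)\big)e(\eta T).
\]
Let $Y_S$ be the contribution of $\varphi S$, and abbreviate $\rho_T=\rho_T(x-y-\lambda(t-s))$. Then
\[
|Y_S(x)|^2\le\frac{C_\eta}T\Big(\int_{\eta T}^t\!\int\rho_T|w(y,s)|^2dy\,ds\Big)\Big(\int_{\eta T}^t\!\int\rho_T|w^\perp(y,s)|^2dy\,ds\Big).
\]
By Lemma \ref{L:trace}, the second bracket is $O(e(\eta T)^2)$, uniformly in $x$. The integral of the first bracket in $x$ is $O(Te(\eta T)^2)$. Hence $\|Y_S\|\le C_\eta e(\eta T)^2$.
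\end{proof}

\begin{theorem}\label{T:L2}
For $t\ge1$ we have $e(t)\lesssim t^{-1/4}$ and $\int_t^\infty D\,ds\lesssim t^{-1/2}$.
\end{theorem}

\begin{proof}
\step{Step 1: $e$ becomes small} The first line of \eqref{key} is $O(T^{-1/4}+\eta^{1/2})$. Among the $n$ times $T=\eta^{-2},\dots,\eta^{-n-1}$ there is one with $\int_{\eta T}^TD\lesssim1/n$. At this time $e(T)\le C\eta^{1/2}+C_\eta n^{-1/2}$. We choose first $\eta$ and then $n$. Since $e$ is nonincreasing, $e(t)\to0$ at a rate depending only on $N$, $c_v$, $\kappa$.

\step{Step 2: the rate} Let $X(T)=\sup_{1\le s\le T}s^{1/4}e(s)$. We have $\int_s^{2s}D^{1/2}\lesssim s^{1/2}e(s)$, so a dyadic sum gives $\int_1^{\eta T}D^{1/2}\lesssim(\eta T)^{1/4}X(T)$. The second entry of the minimum in \eqref{key} now yields
\[
T^{1/4}e(T)\le C+\Big(C\eta^{1/4}+C_\eta\big(e(\eta T)+T^{-1/2}\big)\Big)X(T).
\]
Fix $\eta$ with $C\eta^{1/4}\le1/4$. By Step 1 there is $T_1\lesssim1$ such that the large bracket is at most $1/2$ for $T\ge T_1$. Since $X(T_1)\lesssim1$, we get $X(T)\le C+\frac12X(T)$ for all $T$. The second claim follows from Lemma \ref{L:lyap}.
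\end{proof}

\section{Global well-posedness}\label{sec:5}

We first complete the a priori estimates. We then construct the weak solution, prove its uniqueness, and identify its asymptotic profile.

\subsection{A priori estimates}\label{sec:51}

\begin{lemma}\label{L:Lp}
For $t\ge1$ and $1\le p\le\infty$,
\begin{equation}\label{Lp}
\|V\|_p\lesssim t^{-\sigma_p},\qquad\|\U\|_\infty\lesssim t^{-1/2},\qquad\|(u_x,\theta_x,P_x)\|_p+\|(V-z,z_x,z_{xx})\|_p\lesssim t^{-\frac12-\sigma_p}.
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{T:L2} and \eqref{L1}, $\|V\|_1\lesssim1$ for $t\ge1/2$.

\step{Step 1: reduction} By \eqref{unit} and Theorem \ref{T:L2}, the $H^1$ norms of $u$, $\theta-1$, $P-1$, $q$ are $O(t^{-1/4})$. The equation $(v-1)_t+P(v-1)=\theta-P$ and Lemma \ref{L:v} give
\begin{equation}\label{vinf}
\|v(t)-1\|_\infty\lesssim e^{-ct}+\int_1^te^{-c(t-s)}\|(\theta-P)(s)\|_\infty ds .
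\end{equation}
Since $u_x=\theta-Pv$, it follows that $\|\U\|_\infty\lesssim t^{-1/4}$.

Let $Y=(V_t,z_x)$ and $\N^Y=(\N_t,\rho'*\N)$. Each of the two components of $Y$ satisfies \eqref{Duh}, with the corresponding component of $\N^Y$ as source. Recall that $\N$ is quadratic in $\U$, and that $\|\rho'*f\|_p\lesssim\int\rho(h)\|\Delta_hf\|_pdh$. So Lemma \ref{L:unit} gives, for $t\ge1/2$,
\begin{equation}\label{NY}
\|Y\|\lesssim\bar D^{1/2},\qquad\|\N^Y\|_1\lesssim\|\U\|\bar D^{1/2},\qquad\|\N^Y\|\lesssim\|\U\|_\infty\bar D^{1/2}.
\end{equation}
Conversely, $u_x$ and $-P_x$ are components of $V_t$. Also $q_x=c_v\vartheta_t+(Pu)_x$, so $\|q-\rho*q\|_p\lesssim\|q_x\|_p\lesssim\|V_t\|_p$. Finally $\rho*q=\kappa\,\rho*\vartheta_x-\rho*\big(\kappa\alpha uu_x+(v-1)q\big)$, and $\rho\in L^1\cap L^\infty$. Thus
\begin{equation}\label{conv}
\|(u_x,\theta_x,P_x)\|_p\lesssim\|Y\|_p+t^{-1/4}D^{1/2}.
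\end{equation}

\step{Step 2: $p=2$} Let $X(t)=\sup_{1/4\le s\le t}s^{3/4}D(s)^{1/2}$, $t\ge2$ and $0<\eta\le1/2$. By Theorem \ref{T:L2} there is $t'\in[(1-\eta)t,t]$ with $\bar D(t')\lesssim\eta^{-1}t^{-3/2}$. On $[t',t]$, both norms of $\N^Y$ in \eqref{NY} are $O(t^{-1}X(t))$. By \eqref{Duh} and Lemma \ref{L:G},
\[
\|Y(t)\|\lesssim\eta^{-1/2}t^{-3/4}+t^{-1}X(t)\int_{t'}^t\big((t-s)^{-3/4}+e^{-(t-s)}\big)ds .
\]
With \eqref{conv} this gives $t^{3/4}D(t)^{1/2}\lesssim\eta^{-1/2}+(\eta^{1/4}+t^{-1/4})X(t)$. Taking $\eta$ small, we absorb the last term for large $t$, and get $D\lesssim t^{-3/2}$. Now $\|f\|_\infty^2\lesssim\|f\|\|f_x\|$ and \eqref{vinf} yield $\|\U\|_\infty+\|V\|_\infty\lesssim t^{-1/2}$. In particular,
\[
\|\N^Y(s)\|_1\lesssim s^{-1},\qquad\|\N^Y(s)\|\lesssim s^{-5/4},\qquad s\ge\tfrac12 .
\]

\step{Step 3: $p=1$} Take $t'=t/2$ in \eqref{Duh}. The integral term is $O(t^{-1/2})$ in $L^1$. By \eqref{lin}, the other term is
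\[
\G*Y=\big(\G_t*V+\G_x*\N,\ \rho'*\G*V\big),
\]
with all functions evaluated at time $t/2$. It is $O(t^{-1/2})$ in $L^1$ by Lemma \ref{L:G}. Hence $\|Y\|_1\lesssim t^{-1/2}$.

\step{Step 4: $p=\infty$} Take again $t'=t/2$. The Dirac mass in $\G$ acts only on the bounded functions $u_x$ and $\rho'*v$, and that in $\G_x\Pi$ acts only on the second entry $\N_2$. Therefore
\[
\|Y(t)\|_\infty\lesssim t^{-1/4}\|Y(t/2)\|+e^{-t/2}+\int_{t/2}^t\Big((t-s)^{-3/4}\|\N^Y\|+e^{-(t-s)}\|(\partial_t\N_2,\rho'*\N_2)\|_\infty\Big)ds .
\]
By \eqref{N}, the last norm is $O\big(s^{-1}+s^{-1/2}(\|P_t\|_{H^1}+\|P_x\|_{H^1})\big)$. Since $P_{xx}=-u_{xt}$, \eqref{unit} shows that these $H^1$ norms have mean square $O(s^{-3/2})$ on time intervals of length $1/8$. Hence $\|Y\|_\infty\lesssim t^{-1}$.

By \eqref{conv} and interpolation we obtain the bounds for $V$ and $(u_x,\theta_x,P_x)$. The identity
\[
v-1=(\theta-1)-(P-1)-u_x-(P-1)(v-1)
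\]
then gives $\|\Delta_hV\|_p\lesssim(1+|h|)t^{-\frac12-\sigma_p}$. This implies the bounds for $V-z$, $z_x$ and $z_{xx}$.
\end{proof}

\begin{lemma}\label{L:BV}
If the data also satisfy the hypothesis of Theorem \ref{T2}, then the estimate of that theorem holds.
\end{lemma}

\begin{proof}
In this proof constants depend on $N_1$, which controls $N$.

\step{Step 1: sup norms for $t\le1$} Let $\tilde u$ and $\tilde\vartheta$ be the mollifications of $u_0$ and $\vartheta_0$ at the scale $\sqrt t$. They are bounded, and
\[
\|(u_0-\tilde u,\vartheta_0-\tilde\vartheta)\|^2\lesssim t^{1/2},\qquad\|(\tilde u_x,\tilde\vartheta_x)\|^2\lesssim t^{-1/2}.
\]
Test the equation of $u$ on $[0,t]$ with $u-\tilde u$. Since $\int_0^t\|\theta-1\|^2\lesssim t^{1/2}$, we get
\[
\|u(t)-\tilde u\|^2+\int_0^t\|u_x\|^2ds\lesssim t^{1/2}.
\]
Now \eqref{UG} applies to \eqref{Y2} with $r=1/2$. So $Y_2+\|u_x\|^2+\int_{I_t}\|P_x\|^2\lesssim t^{-1/2}$ and $\int_{I_t}M^2\lesssim1$. In addition $\|u-\tilde u\|_\infty^2\lesssim t^{1/4}t^{-1/4}$, so $u$ is bounded. Testing the equation of $\vartheta$ with $\vartheta-\tilde\vartheta$ then gives
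\[
\|\vartheta(t)-\tilde\vartheta\|^2+\int_0^t\|\theta_x\|^2ds\lesssim t^{1/2}.
\]
Hence \eqref{UG} applies to \eqref{Y3} with $r=1/2$, and to \eqref{Y4} with $r=3/2$. As before, $\theta$ is bounded, and now $M\lesssim t^{-1/2}$. So \eqref{UG} applies to \eqref{Y5} with $r=3/2$. This gives $\|q_x\|\lesssim t^{-3/4}$ and $\|q\|_\infty\lesssim t^{-1/2}$.

\step{Step 2: $L^1$ norms for $t\le1$} Since $\theta$ is bounded, the flux in \eqref{ent} is at most $\varepsilon$ times the dissipation density plus $C_\varepsilon\E$. Multiply \eqref{ent} by $e^{-|x-k|}$, $k\in\mathbb Z$, and apply Gronwall's inequality. We obtain
\[
\sup_{t\le1}\int_k^{k+1}|(v-1,u,\theta-1)|^2dx+\int_0^1\!\!\int_k^{k+1}\theta_x^2\,dx\,dt\lesssim\int e^{-|x-k|}|(v_0-1,u_0,\theta_0-1)|^2dx .
\]
The square roots of the right sides have sum at most $C\sum_j\sup_{[j,j+1]}|(v_0-1,u_0,\theta_0-1)|\lesssim1$. Thus
\[
\sup_{t\le1}\|(v-1,u,\theta-1)\|_1+\int_0^1\|\theta_x\|_1dt\lesssim1 .
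\]

\step{Step 3: total variation} Differentiate \eqref{vrep} in $x$, using $\partial_x\int_s^tP\,dr=u(s)-u(t)$. By Step 2, $\|v_x\|_1\lesssim1$ for $t\le1$. For $t\ge1$ we use $v_{xt}+Pv_x=\theta_x-vP_x$ with Lemmas \ref{L:v} and \ref{L:Lp}, and get $\|v_x\|_1\lesssim t^{-1/2}$. The other bounds for $t\ge1$ are in Lemma \ref{L:Lp}.
\end{proof}

\subsection{Global existence and uniqueness}

\begin{theorem}\label{T:wp}
Under \eqref{data}, equation \eqref{NS} has a unique global weak solution. It satisfies \eqref{Lp}, $C^{-1}\le v,\theta\le C$ for $t\ge1$, and $\int V(t)\,dx=\int V_0\,dx$ for $t\ge1$. Theorem \ref{T2} holds for this solution.
\end{theorem}

\begin{proof}
\step{Step 1: existence} Mollify $(v_0-1,u_0,\theta_0-1)$ with compactly supported kernels, and multiply by cutoff functions. By the convexity of $\theta-1-\log\theta$, the resulting data satisfy \eqref{data} uniformly. They also satisfy the hypothesis of Theorem \ref{T2} uniformly if the original data do. Moreover $V_0^n\to V_0$ in $L^1$ and almost everywhere.

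Let $(v^n,u^n,\theta^n)$ be the solutions from Proposition \ref{prop:K}. By Lemma \ref{L:smooth}, the functions $u^n$, $\theta^n-1$, $P^n-1$, $q^n$ are bounded in $L^\infty(t_0,T;H^1)\cap H^1(t_0,T;L^2)$ for $0<t_0<T$. Along a subsequence they converge locally uniformly on $\R\times(0,\infty)$. Since $M\lesssim\tau^{-3/4}$, formula \eqref{vrep} shows that $v^n(x,t)$ converges for almost every $x$ and all $t$. The same is then true of $u^n_x=\theta^n-P^nv^n$ and $\theta_x^n=v^nq^n/\kappa$ for $t>0$.

Since $\|J^n\|\lesssim\tau^{-3/4}$, we may pass to the limit in Definition \ref{def}(3). The lower bound $\theta^n\ge\exp(-C-C\Sigma_n^{1/2})$ from the proof of Lemma \ref{L:v} and Fatou's lemma give $\theta>0$ almost everywhere. All the bounds pass to the limit by lower semicontinuity. Finally, test Definition \ref{def}(3) with $\chi(x/R)$, where $\chi$ is a cutoff function, and let $R\to\infty$. Since $J\in L^1(0,T;L^2)$, this shows that $\int V\,dx$ is conserved.

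\step{Step 2: uniqueness} Consider two solutions with the same data on $[0,T]$, marked by $a$ and $b$, and write $[f]=f^a-f^b$. Constants may now depend on the solutions and on $T$. Put
\[
Z=\alpha\int_0^t[q-Pu]\,ds,\qquad\Xi=\int_0^t\|[u_x]\|^2ds,\qquad\beta=t^{-3/4}+\|u^a\|_\infty^2+\|u^b\|_\infty^2\in L^1(0,T).
\]
Then $Z\in W^{1,1}(0,T;L^2)$, $Z_x=[\vartheta]=[\theta]+\frac\alpha2(u^a+u^b)[u]$, and $\|[v]\|^2\le t\,\Xi$. Moreover
\[
v^a[P]=[\theta]-[u_x]-P^b[v],\qquad v^a[q]=\kappa[\theta_x]-q^b[v],\qquad\|P^b\|_\infty+\|q^b\|\lesssim t^{-3/4}.
\]
The energy identity for $[u]$ gives
\begin{equation}\label{un1}
(\|[u]\|^2)'+c\,\Xi'\lesssim\|[\theta]\|^2+\beta\,\Xi .
\end{equation}
For $Z$ we have
\[
\Big(\int v^aZ^2\Big)'=\int u_x^aZ^2+2\alpha\int\big(\kappa[\theta_x]-q^b[v]\big)Z-2\alpha\int v^a\big(u^a[P]+P^b[u]\big)Z .
\]
The three terms that need care are estimated by
\begin{align*}
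\int[\theta_x]Z&=-\int[\theta][\vartheta]\le-\tfrac12\|[\theta]\|^2+C\beta\|[u]\|^2,\\
\Big|\int q^b[v]Z\Big|&\lesssim t^{-1/4}\,\Xi^{1/2}\|Z\|^{1/2}\|[\vartheta]\|^{1/2}\le\varepsilon\|[\vartheta]\|^2+C_\varepsilon\beta\,(\Xi+\|Z\|^2),\\
\Big|\int v^au^a[P]Z\Big|&\le\varepsilon\big(\|[\theta]\|^2+\Xi'\big)+C_\varepsilon\beta\,(\Xi+\|Z\|^2).
\end{align*}
Hence, for small $\varepsilon$,
\[
\Big(\int v^aZ^2\Big)'+c\|[\theta]\|^2\le C\varepsilon\,\Xi'+C_\varepsilon\beta\,\big(\|Z\|^2+\|[u]\|^2+\Xi\big).
\]
Add a small multiple of \eqref{un1}, and then fix $\varepsilon$. Gronwall's inequality gives $Z=[u]=0$ and $\Xi=0$, so the solutions coincide.
\end{proof}

\subsection{Convergence to diffusion waves}

It remains to prove \eqref{profile}, which completes the proof of Theorem \ref{T1}.

\begin{theorem}\label{T:prof}
The weak solution satisfies \eqref{profile}.
\end{theorem}

\begin{proof}
Lemmas \ref{L:red} and \ref{L:trace} and equation \eqref{HC} concern mollified quantities. Their proofs use only the equation $V_t=J_x$ and bounds that the weak solution inherits, so they remain valid for it. We have $W_i(+\infty,t)=m_i$. By \eqref{Lp} and \eqref{d},
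\begin{gather*}
\|w\|_p\lesssim t^{-\sigma_p},\qquad\|(w_x,f,f_x)\|_p\lesssim t^{-\frac12-\sigma_p},\qquad\|d\|+\|d\|_\infty\lesssim t^{-3/4},\\
\|\mathfrak m\|_1\lesssim t^{-1},\quad\|\mathfrak m\|_\infty\lesssim t^{-5/4},\quad\|H_j\|_1\lesssim t^{-3/2},\quad\|\mathcal F_i\|_1\lesssim t^{-1/2},\quad\|\mathcal F_i\|_\infty\lesssim t^{-1}.
\end{gather*}
Also $(v-1,u,\theta-1)-\sum_iw_ir_i$ is $O(t^{-\frac12-\sigma_p})$ in $L^p$. By interpolation, it suffices to show that $\|w_i-\omega_i\|_\infty=o(t^{-1/2})$ and $\|w_i-\omega_i\|_1\to0$.

\step{Step 1: convergence in $L^\infty$} By \eqref{HC},
\[
\Phi_i(t)=\Gamma_i(t-1)*\Phi_i(1)+\int_1^t\Gamma_i(t-s)*\mathcal F_i(s)\,ds .
\]
The function $\partial_x\Phi_i(1)$ is integrable, with integral $h_i(m_i)$. Thus the first term minus $h_i(\Omega_i(t))$ tends to zero uniformly. We split the time integral at $\eta t$ and $(1-\eta)t$. By the bounds on $\|\mathcal F_i\|_1$ and $\|\mathcal F_i\|_\infty$, the first and last pieces are $O(\eta^{1/2})$ and $O(\eta)$ in $L^\infty$.

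On the middle piece, $\Gamma_i(x,t-s)\le C_\eta\rho_t(x-\lambda_i(t-s))$ and $\|\partial_x\Gamma_i\|_1\le C_\eta t^{-1/2}$. The terms $\partial_x(\varphi_if_i)$ and $O(\mathfrak m)$ in \eqref{HC} therefore contribute at most $C_\eta t^{-1/4}$. By the Cauchy-Schwarz inequality and Lemma \ref{L:trace}, the term $\varphi_iS_i$ contributes at most
\[
C_\eta\Big(\int_{\eta t}^t\|w\|_\infty^2ds\Big)^{1/2}t^{-1/4}\le C_\eta t^{-1/4}.
\]
Letting $t\to\infty$ and then $\eta\to0$, we get $\|\Phi_i-h_i(\Omega_i)\|_\infty\to0$. Since $W_i$ and $\Omega_i$ are bounded, $\|W_i-\Omega_i\|_\infty\to0$. Their second derivatives are $O(t^{-1})$, so Landau's inequality gives $\|w_i-\omega_i\|_\infty=o(t^{-1/2})$.

\step{Step 2: convergence in $L^1$} Write $S_i=\sum_{j\ne i}b_{ij}w_j^2+\sum_{j<k}b_{ijk}w_jw_k$, and put
\[
\tilde w=w_i-\omega_i+\sum_{j\ne i}\frac{b_{ij}}{\lambda_i-\lambda_j}\,w_j^2 .
\]
By \eqref{red} and \eqref{sq}, the terms $b_{ij}(w_j^2)_x$ cancel in the equation of $\tilde w$:
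\[
(\partial_t+\lambda_i\partial_x-\nu_i\partial_x^2)\tilde w=\partial_x\mathcal R+\partial_x^2f_i+\mathcal H,\qquad\mathcal R=-b_i(w_i^2-\omega_i^2)-\sum_{j<k}b_{ijk}w_jw_k+O(\mathfrak m),
\]
where $\|\mathcal H\|_1\lesssim t^{-3/2}$. For $j\ne k$, $\|\omega_j\omega_k\|_1$ decays exponentially. So Step 1 and the $L^1$ bounds give $\|\mathcal R\|_1=o(t^{-1/2})$. Moreover
\[
\|\Gamma_i(t-s)*\partial_x^2f_i(s)\|_1\lesssim s^{-1/2}\min\{(t-s)^{-1},(t-s)^{-1/2}\}\le s^{-1/2}(t-s)^{-3/4}.
\]
Duhamel's formula from a time $T\ge1$ now gives
\[
\|\tilde w(t)\|_1\lesssim\|\Gamma_i(t-T)*\tilde w(T)\|_1+\sup_{s\ge T}s^{1/2}\|\mathcal R(s)\|_1+t^{-1/4}+T^{-1/2}.
\]
As $t\to\infty$, the first term tends to $|\int\tilde w(T)\,dx|$. This is $O(T^{-1/2})$, because $w_i$ and $\omega_i$ have the same mass. Letting $T\to\infty$, we get $\|\tilde w(t)\|_1\to0$, and hence $\|w_i-\omega_i\|_1\to0$.
\end{proof}

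\appendix
\section{Coefficients of the diffusion waves}\label{sec:A}

For $A$ and $B$ in \eqref{lin}, the vectors in \eqref{eig} satisfy
\[
Ar_i=\lambda_ir_i,\qquad l_i\cdot r_j=\delta_{ij},\qquad l_i\cdot Br_i=\nu_i .
\]
Substituting $v=1+V_1$, $u=V_2$ and $\theta=1+V_3-\alpha V_2^2/2$ into $F$, we find the quadratic part
\[
F_2(V)=\Big(0,\ V_1^2-V_1V_3-\tfrac\alpha2V_2^2,\ \alpha(V_3-V_1)V_2\Big).
\]
Thus $F_2(r_2)=0$, and $F_2(r_i)=\gamma\,(0,\,1-\alpha/2,\,\alpha\lambda_i)$ for $i=1,3$. In all three cases,
\[
l_i\cdot F_2(r_i)=\frac{\lambda_i}2\Big(1+\frac\alpha2\Big)=\frac{\lambda_i(\gamma+1)}4=b_i .
\]

\end{document}
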